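# How many Dehn surgeries can two knots share?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kegel and Piccirillo conjectured that two distinct knots can share arbitrarily many integer surgeries. We disprove this: there is a universal bound on the number of shared slopes not of the form 1/q. The exception is necessary, since every finite set of slopes 1/q is shared by arbitrarily many distinct knots. We also give a universal bound on the number of common Dehn fillings of two distinct one-cusped hyperbolic 3-manifolds.

## 1. Introduction

Write E(K) for the exterior of a knot K ⊂ S³ and K(r) for its r-surgery. Manifolds are oriented, and homeomorphisms preserve orientation unless we say otherwise. Put

Sh(K,K′) = { r ∈ ℚ : K(r) ≅ K′(r) }.

### Previous results

Lickorish [Li] found the first distinct knots with a shared surgery. Hayden, Piccirillo and Wakelin [HPW] showed that every rational slope is shared by some pair. The largest known number of slopes shared by one pair is four, due to Kegel and Piccirillo [KP]. They conjectured that a pair can share arbitrarily many integer slopes, and asked whether every finite set of rationals is shared by some pair [KP, §4].

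In the other direction, Sh(K,K′) is finite when K ≠ K′. Baker, Kegel and McCoy [BKM, Theorem A.16] bound its denominators, and Sorya [So] gives an effective bound on its size. Both bounds depend on the knots. Futer, Purcell and Schleimer [FPS1, FPS2] control common fillings of hyperbolic manifolds, with bounds that depend on the systoles.

### New results

**Theorem A.** *There is a universal constant N such that, for all distinct knots K and K′, the set Sh(K,K′) contains at most N slopes not of the form 1/q with q ∈ ℤ∖{0}. If no JSJ torus of E(K) has winding number zero, for instance if K is hyperbolic, then |Sh(K,K′)| ≤ N.*

**Theorem B.** *For every finite set S ⊂ {1/q : q ∈ ℤ∖{0}} and every m, there are pairwise distinct knots K₁,…,K_m with K₁(r) ≅ ⋯ ≅ K_m(r) for all r ∈ S.*

Theorem A disproves the Kegel–Piccirillo conjecture and answers their question negatively. Together the theorems say that, for a set S ⊂ ℚ, the numbers |S ∩ Sh(K,K′)| are bounded over all distinct pairs if and only if S contains only finitely many slopes 1/q.

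**Theorem C.** *There is a universal constant N such that two orientable one-cusped hyperbolic 3-manifolds with N pairwise non-homeomorphic Dehn fillings in common are homeomorphic. Here homeomorphisms may reverse orientation.*

We do not compute N.

### Method

The key idea of [HPW] is to build a shared surgery from exchangeable copies of the dual knot, the core of the surgery torus. The copies are linked in a way that disappears when either is deleted. The construction for Theorem B is similar, adding one exchangeable copy for each slope (§2).

For Theorems A and C, we show that many shared surgeries force a single manifold whose symmetries exchange the dual knots with copies of themselves (§§4–5). These exchanges then combine to identify the knots (§§3, 6). The analytic ingredient is a bound on the *sum* of the length changes of short geodesics under Dehn filling, independent of how many there are.

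### Standard facts

A compact manifold is called hyperbolic if its interior has a complete hyperbolic metric of finite volume.

**(F1)** A homeomorphism of nontrivial knot exteriors sends (μ,λ) to ±(μ′,λ′) [GL].

**(F2)** The outermost JSJ piece of a nontrivial knot exterior is a torus knot exterior, a cable space, a composing space, or hyperbolic. It is the exterior of a link L₀ ∪ L₁ ∪ ⋯ ∪ L_n in which L₁ ∪ ⋯ ∪ L_n is an unlink. The meridian of L₀ is that of the knot. For i ≥ 1, a nontrivial knot exterior is *spliced* to L_i, that is, glued with meridian and longitude interchanged. In a composing space the Seifert fibre is the meridian of the knot and of each summand [Bu].

**(F3)** Suppose incompressible tori cut a manifold into hyperbolic and Seifert pieces, none of them T² × I, and no fibrations of adjacent pieces match. Then these are the JSJ tori [AFW, §1.6].

**(F4)** By Mostow–Prasad rigidity, a homeomorphism of hyperbolic manifolds is homotopic to an isometry. The isometries preserving a cusp torus T act on H₁(T) through a rotation group of order 1, 2, 3, 4 or 6. The kernel of this action is a finite group of translations of T.

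## 2. Proof of Theorem B

A *block* is a compact 3-manifold x with an *outer* boundary torus carrying a basis (μ,λ), oriented as for a knot exterior. It may have one further, *inner*, boundary torus. Isomorphisms of blocks preserve (μ,λ). Write −x for the same manifold with basis (−μ,−λ), and call x *reversible* if x ≅ −x.

### Two operations on blocks

Let [x,y] be the exterior of the Borromean rings L₀ ∪ L₁ ∪ L₂ with x spliced to L₁ and y spliced to L₂. Its outer torus is that of L₀.

The Borromean rings have rotations reversing any two components and preserving the orientation of the third. They also have a symmetry exchanging L₁ and L₂, visible when these are drawn as a Bing double. After composing with rotations, this symmetry respects the orientations of L₁ and L₂. It then reverses L₀, because the triple linking number is nonzero and antisymmetric. Hence

$$[-x,y]\cong-[x,y],\qquad [y,x]\cong-[x,y].\tag{1}$$

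**Lemma 2.1.** *There is a hyperbolic link A ∪ U, with unknotted components and linking number 4, such that no self-homeomorphism of its exterior preserves the torus of U and acts on its homology by −1.*

*Proof.* Put
$$R=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad L=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad B=\begin{pmatrix}14&-5\\31&-11\end{pmatrix}.$$
The action of the braid group B₄ on slopes of the four-punctured sphere is given by σ₁, σ₃ ↦ R and σ₂ ↦ L⁻¹. Hyperbolic conjugacy classes in PSL₂(ℤ) correspond bijectively to cyclic positive words in L and R that use both letters.

Since B has trace 3, it is conjugate to RL. So B is the image of a 3-braid β conjugate to σ₁σ₂⁻¹. Let A be the closure of the 4-braid βσ₃ and let U be its axis. By Markov destabilisation A is unknotted. The matrix of βσ₃ is
$$M=BR=\begin{pmatrix}14&9\\31&20\end{pmatrix}=L^2R^4LRL.$$

As M is hyperbolic, the braid is not periodic and no reducing curve encloses exactly two punctures. Distinct curves enclosing three punctures intersect. A reducing curve of that kind would therefore be invariant, and the fourth puncture would be fixed, although A is connected. So the braid is pseudo-Anosov and the link is hyperbolic.

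A homeomorphism as in the statement would act by −1 on the homology of the exterior. It would thus reverse both the base and the fibre of the fibration by punctured discs. Then M would be conjugate to M⁻¹ in PGL₂(ℤ) by a matrix of determinant −1. Conjugating M⁻¹ by diag(1,−1) gives the word for M read backwards. But the cyclic word L³R⁴LR differs from its reverse. ∎

Let G(x) be the exterior of A ∪ U with x spliced to A. Its outer torus is that of U. Deleting a component of A ∪ U leaves an unknot, and deleting a Borromean component leaves an unlink. Filling along meridians therefore gives:

**(E)** If x and y are knot exteriors with their standard bases, so are G(x) and [x,y]. If moreover x is the unknot exterior, so are G(x) and [x,y].

All blocks below are built by G, [·,·] and sign changes from the Whitehead link exterior and exteriors of nontrivial twist knots. By (F3) the splicing tori are their JSJ tori. Let ε = ±1.

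**(R1)** If G(x) ≅ εG(x′), then ε = 1 and x ≅ x′.

Indeed, the isomorphism preserves the outermost piece, so ε = 1 by Lemma 2.1. Both boundary tori of that piece carry its rational homology isomorphically, so the action on the torus of A is also trivial.

**(R2)** Suppose y is irreversible and not homeomorphic to x. If [x,y] ≅ ε[x′,y], then x ≅ εx′.

Indeed, the isomorphism preserves the outermost Borromean piece and each of its three tori. It preserves the longitudes up to sign, as they are null-homologous. By (F4) it acts on the tori by signs ε₀, ε₁, ε₂. It therefore extends to S³, and the triple linking number gives ε₀ε₁ε₂ = 1. Here ε₀ = ε and ε₂ = 1.

### The construction

Let S = {r₁,…,r_n}. A *pattern* is a block z of the above kind, with inner torus on a Whitehead link piece, such that z(∞) is the unknot exterior and every z(r_j) is a knot exterior. Here z(r) denotes filling of the inner torus.

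The Whitehead link exterior is a pattern. Its 1/q-fillings are exteriors of nontrivial twist knots with pairwise distinct Alexander polynomials. Counting JSJ pieces shows that, for any pattern z, the manifolds z(r_j) are pairwise non-homeomorphic.

Given a pattern z, define
$$x_0=G(z),\qquad y_k=x_{k-1}(r_k),\qquad x_k=[x_{k-1},y_k],\qquad \Theta(z)=x_n .$$
By (E), each x_k is a pattern. Induction on k gives two properties.

* For j > k, the block x_k(r_j) is irreversible. For k = 0 this is (R1), and the inductive step is (R2). In particular every y_k is irreversible.
* For j ≤ k, the block x_k(r_j) is reversible. For j = k it is [y_k,y_k], and the second relation in (1) applies. For j < k, use the first relation.

Suppose z and z′ are patterns with z(r_j) ≅ z′(r_j) for all j. They produce the same blocks y_k, so the patterns ±Θ(z) and ±Θ(z′) all have isomorphic r_j-fillings. If Θ(z) ≅ εΘ(z′), then n applications of (R2) and one of (R1) give ε = 1 and z ≅ z′.

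Start with the Whitehead pattern and repeatedly replace each z by the two patterns ±Θ(z). This gives arbitrarily many pairwise non-isomorphic patterns with isomorphic r_j-fillings for every j.

Splice the outer torus of each such z to the exterior of the non-invertible hyperbolic knot 8₁₇ [Ka]. The ∞-filling of the result is S³, so the result is the exterior of a knot K_z. Its meridian and longitude are those of the inner Whitehead component. The knots K_z thus share all their r_j-surgeries.

A homeomorphism E(K_z) → E(K_{z′}) preserves the unique JSJ piece homeomorphic to E(8₁₇). By (F1) and non-invertibility it acts trivially on the homology of the boundary of that piece. Hence z ≅ z′, and the knots are pairwise distinct. ∎

## 3. The exchange lemma

We use the following observation several times.

**Cancellation.** Let 𝒜 and 𝒜′ be finite multisets with 𝒜 + {a_i} = 𝒜′ + {a′_i} for all i, where the a_i are not all equal. Then 𝒜 = 𝒜′ and a_i = a′_i for all i. Otherwise the nonzero formal difference 𝒜′ − 𝒜 = {a_i} − {a′_i} would determine a_i.

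A *cap* on a boundary torus is a compact manifold attached along its whole boundary to that torus, considered up to homeomorphism relative to the torus. Each cap also carries a *tag*, an element of an arbitrary set. Homeomorphisms transport caps, keeping their tags. The result depends only on the induced map on the homology of the boundary.

**Lemma 3.1.** *Let X and X′ be hyperbolic, with distinguished boundary tori T and T′. Cap all their other boundary tori, obtaining Z and Z′. For i in an index set of size at least two, let W_i and W′_i be caps on T and T′, where the W_i have pairwise distinct tags. Suppose g_i : X → X′ is an isometry carrying the caps of Z ∪ W_i to those of Z′ ∪ W′_i.*

1. *For i ≠ j, some isometry of the form h_{ij} = g_i(g_j⁻¹g_i)^e carries T to T′ and W_i to W′_i.*
2. *The h_{ij} induce at most six different maps H₁(T) → H₁(T′).*
3. *Suppose the h_{ij} for four pairwise disjoint pairs (i,j) induce the same map β. Then some homeomorphism Z → Z′ induces β. It extends to Z ∪ W_i → Z′ ∪ W′_i for every i such that some h_{ij} induces β.*

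The point is that g_i need not carry T to T′.

*Proof.* (1) Let t_i be the tag of W_i. By cancellation it is also the tag of W′_i. Let D_t and D′_t be the sets of caps of Z and Z′ with tag t. Then g_i(D_t) = D′_t for t ≠ t_i, and
$$g_i(D_{t_i}\cup\{W_i\})=D'_{t_i}\cup\{W'_i\}.$$

We argue as in the involution principle of [GM]. Put V₀ = W_i. As long as g_iV_e ≠ W′_i, put V_{e+1} = g_j⁻¹g_iV_e, which lies in D_{t_i}. The V_e are distinct, because the map is injective and V₀ ∉ D_{t_i}. So the process stops, proving (1). Note also that

$$h_{ij}(D_t)=D'_t\quad\text{for } t\notin\{t_i,t_j\}.\tag{2}$$

(2) This is (F4).

(3) By (F4), the isometries taking T to T′ and inducing β form a torsor under a finite abelian group Γ of rank at most two. Identify the torsor with Γ, and let h₁,…,h₄ be the four given elements. By (2), for every tag t the set Γ_t = {h ∈ Γ : h(D_t) = D′_t} contains at least three of them. Each Γ_t is a coset of a subgroup.

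These cosets have a common point, by a Helly-type argument (compare [DS]). Fix a prime p and project to the p-primary part of Γ. The three differences h_k − h₄ generate a p-group of rank at most two. By the Burnside basis theorem, one of them is an integer combination of the other two. So one of the four projected points is an integer affine combination of the other three. That point lies in every coset containing any three of the four.

Choose such a point for every p. A coset is the product of its primary projections, so the resulting h ∈ Γ lies in every Γ_t. Thus h extends over all caps of Z. The last assertion follows from (1). ∎

## 4. Short geodesics under Dehn filling

For hyperbolic P and small τ, let Σ_τ(P) be the link of closed geodesics of length less than τ. The *normalised length* of a slope s is its length on the cusp torus rescaled to have area one. If it is at least 8, then P(s) is hyperbolic [HK2].

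Let s* ⊂ P(s) be the dual knot. Call τ *good* for (P,s) if some self-homeomorphism of P(s), equal to the identity on the boundary, takes Σ_τ(P) ∪ s* to Σ_τ(P(s)).

**Proposition 4.1.** *There are universal constants ε, C, L₀ > 0 with the following property. If s has normalised length L ≥ L₀, then the set of τ ∈ [ε,2ε] that are not good for (P,s) has measure at most C/L².*

Below, C and c denote positive universal constants that may change from line to line. Until §4.4, P has one cusp.

### 4.1 The cone deformation

We use these results of Hodgson and Kerckhoff [HK1, §§2, 4, 5], valid for L ≥ 7.515.

**(a)** There is a smooth family M_t of hyperbolic cone structures on P(s), with cone angle α along s*, where t = α² ∈ (0,4π²]. Let ℓ be the length of s*. As t → 0, the structures converge to the complete structure on P, and α/ℓ → L². The maximal tube about s* always has radius at least 0.531 and boundary area at least 1/2.

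**(b)** If a tube of radius R about s* is embedded, then |(α/ℓ) dℓ/dα − 1| ≤ 1/sinh²R.

**(c)** Up to a Lie derivative, the t-derivative of the metric is 2η. Here η is a symmetric tangent-bundle-valued 1-form with D\*η = 0 and D\*Dη + η = 0, and D is the exterior covariant derivative. For an embedded tube U of radius R about s*,
$$\int_{M_t\setminus U}|\eta|^2+|D\eta|^2\le \frac{\operatorname{area}(\partial U)}{(\alpha\sinh R)^4}.$$

(In [HK1, §2] the integral is bounded by the boundary term of a standard form −ω_m/(4α²) + zω_l. The maximum of that term over z ∈ ℂ is at most the right-hand side.)

A tube of radius R has boundary area αℓ sinh R cosh R. Applying (a) and (b) to the maximal tube gives
$$\Big|\frac{d}{d\alpha}\frac{\alpha}{\ell}\Big|\le\frac1{\ell\sinh^2R}\le 2\alpha\coth R\le C.$$
So α/ℓ ≥ L²/2 throughout, once L₀ is large.

Fix t and write M = M_t. Let U be the tube about s* with boundary area a₀ = e⁻²⁰/4. Since αℓ ≤ 8π²/L², its radius R is at least 10 when L₀ is large. By (a), the 10-neighbourhood of U is still an embedded tube. Put M₀ = M ∖ int U. By (c),

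$$\int_{M_0}|\eta|^2+|D\eta|^2\le a_0^{-1}\Big(\frac{\ell}{\alpha}\coth R\Big)^2\le CL^{-4}.\tag{3}$$

The distance to s* is convex in a tube, and no closed geodesic other than s* lies within that tube. So closed geodesics of length less than 1, other than s*, stay at distance at least 9 from U.

Inside U, interpolate the warping functions sinh and cosh to exponentials. This gives a complete metric on M ∖ s*, unchanged on M₀, with curvature in [−2,−1/2]. The Margulis lemma for such metrics provides a universal ε < 1/10 with the following property: the primitive closed geodesics in M ∖ s* of length less than 3ε are simple, and have disjoint embedded tubes of radius 3. Fix this ε, and enlarge L₀ so that ℓ < ε throughout.

Let γ₁,…,γ_m be those geodesics with length in [ε,2ε]. Let A_k be the closed tube of radius 1 about γ_k, and let A₀ be the closed 1-neighbourhood of U. The sets A₀,…,A_m are disjoint, and their 1-neighbourhoods have volume at most C.

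### 4.2 A packing estimate

**Lemma 4.2.** *For every j ∈ {0,…,m}, we have* $\sum_{k=1}^m e^{-2d(A_j,A_k)}\le C$.

*Proof.* Put d = d(A_j,·) and f = cosh d, and let g be the metric. Since the cone angle is at most 2π, a shortest path from a nonsingular point to A_j passes through no singular point.

In ℍ³, the hyperbolic cosine F of the distance from a point satisfies Hess F = Fg. Developing along a shortest path gives such a function touching f from above at any given nonsingular point. So, on the nonsingular set, the distribution
$$\Pi=fg-\operatorname{Hess}f$$
is a positive semidefinite tensor-valued measure. Its trace ν = 3f − Δf is a positive measure.

Put w = (sinh max(d,1))⁻³. Integration by parts gives
$$\int w\,d\nu=\int 3fw+\langle\nabla f,\nabla w\rangle .$$
The singular locus contributes nothing, because f is Lipschitz and a cutoff at distance δ from s* has gradient of L¹-norm O(δ). Where d > 1 the integrand vanishes almost everywhere, since |∇d| = 1. Therefore

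$$\int w\,d\nu\le C\operatorname{vol}\{d\le1\}\le C.\tag{4}$$

On A_k, for k ≥ 1, write the metric as dρ² + sinh²ρ dθ² + cosh²ρ dz². The Killing field V = ∂_z satisfies ∇_V V = −sinh ρ cosh ρ ∂_ρ. Fix a smooth bump function ψ(ρ) with values in [0,1], supported in ρ < 1 and equal to 1 for ρ ≤ 1/2. Since div V = 0 and Vψ = 0, we have ∫ψ V(Vf) = 0. Using |∇f| ≤ f,
$$\int\psi\,\Pi(V,V)=\int\psi\,(f\cosh^2\rho-\sinh\rho\cosh\rho\;\partial_\rho f)\ \ge\ \frac12\int\psi f .$$

Also Π(V,V) ≤ cosh²(1) ν on A_k. The length of γ_k is at least ε, so ν(A_k) ≥ c e^{d(A_j,A_k)}. The diameter of A_k is at most 3, so w ≥ c e^{−3d(A_j,A_k)} on A_k. Now sum over k and use (4). ∎

### 4.3 The total change of length

**Lemma 4.3.** $\displaystyle\sum_{k=1}^m\Big|\frac{d}{dt}\operatorname{length}(\gamma_k)\Big|\le C/L^2.$

*Proof.* By the first variation formula, the k-th term is at most 2ε sup_{γ_k}|η|. The form η solves the elliptic equation (D\*D + DD\* + 1)η = 0. Unit balls centred on a lift of γ_k map to A_k with multiplicity at most 1 + 2/ε. Interior elliptic estimates therefore bound the k-th term by C‖η‖_{L²(A_k)}. We bound the sum of these norms by duality.

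Let ℋ be the completion of the smooth tangent-bundle-valued 1-forms on M₀ for the inner product
$$B(\zeta,\xi)=\int_{M_0}\langle\zeta,\xi\rangle+\langle D\zeta,D\xi\rangle .$$
Multiplication by a Lipschitz function preserves ℋ. Let F equal η/‖η‖_{L²(A_k)} on each A_k with k ≥ 1 for which this norm is nonzero, and let F be zero elsewhere. By the Riesz representation theorem there is ζ ∈ ℋ with B(ζ,ξ) = ∫⟨F,ξ⟩ for all ξ ∈ ℋ. Put
$$b_j^2=\int_{A_j\cap M_0}|\zeta|^2+|D\zeta|^2,\qquad b=\max_{0\le j\le m}b_j .$$

Take ξ = φζ with φ = e^{−2d(A_j,·)}. This is the decay rate in the geometric inflexibility of Brock and Bromberg [BB]. Since |dφ| ≤ 2φ, the integrand of B(ζ,φζ) satisfies
$$\varphi(|\zeta|^2+|D\zeta|^2)+\langle D\zeta,d\varphi\wedge\zeta\rangle\ \ge\ \varphi\,(|\zeta|-|D\zeta|)^2\ \ge0.$$
On A_j it equals |ζ|² + |Dζ|². Hence, by Lemma 4.2,
$$b_j^2\le\int\varphi\langle F,\zeta\rangle\le\sum_{k\ge1} e^{-2d(A_j,A_k)}\,b_k\le Cb .$$
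This holds for every j, so b ≤ C.

Now let χ = min(1, d(U,·)). It vanishes on ∂M₀ and equals 1 outside A₀. Integrating by parts and using D\*Dη + η = 0 gives B(χζ,η) = 0. Thus
$$\sum_{k\ge1}\|\eta\|_{L^2(A_k)}=B(\zeta,\chi\eta)-B(\chi\zeta,\eta)=\int_{A_0\cap M_0}\langle D\zeta,d\chi\wedge\eta\rangle-\langle d\chi\wedge\zeta,D\eta\rangle .$$
The right side is at most b₀B(η,η)^{1/2}, which is at most C/L² by (3). ∎

### 4.4 Proof of Proposition 4.1

First suppose P has one cusp. The closed geodesics of length less than 3ε in M_t ∖ s* are nondegenerate and stay a definite distance from U. By the implicit function theorem and Arzelà–Ascoli, they move in smooth families, and can appear or disappear only at length 3ε.

Integrating Lemma 4.3 over t shows that the set of values in [ε,2ε] ever taken by their lengths has measure at most C/L². Choose τ outside this set and outside the length spectrum of P. The geodesics of length less than τ remain simple and disjoint, so they move by an isotopy in the complement of s*. For small t they form Σ_τ(P). At t = 4π² they form Σ_τ(P(s)) ∖ s*. So Σ_τ(P) ∪ s* is *isotopic* to Σ_τ(P(s)).

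If P has other cusps, fill them along slopes tending to infinity. This gives one-cusped manifolds P_n with links of cores C_n, in which the normalised length of s tends to L. Take τ outside the length spectra of P and P(s). For large n, Thurston's Dehn filling theorem gives, up to isotopy,
$$\Sigma_\tau(P_n)=\Sigma_\tau(P)\cup C_n,\qquad \Sigma_\tau(P_n(s))=\Sigma_\tau(P(s))\cup C_n .$$

By the one-cusped case and Fatou's lemma, for τ outside a set of measure at most C/L² there are arbitrarily large n for which Σ_τ(P) ∪ s* ∪ C_n is isotopic to Σ_τ(P(s)) ∪ C_n in P_n(s).

Distinct oriented closed geodesics are not freely homotopic. So the isotopy returns each component of C_n to itself with its orientation. Removing C_n gives a self-homeomorphism of P(s) that fixes a nonzero homology class on every boundary torus. By (F4) it acts trivially on the homology of these tori, so it can be made the identity on the boundary. Hence τ is good. ∎

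## 5. Hyperbolic pieces

Two slopes of normalised length at most L have intersection number at most L². So the number of such slopes on a cusp is bounded in terms of L alone.

**Proposition 5.1.** *There are universal constants L₁ and N₁ with the following properties. Let P and P′ be hyperbolic, with distinguished boundary tori T and T′.*

1. *Among slopes on T of normalised length at least L₁, at most three give any one manifold P(s).*
2. *Cap the other boundary tori of P and P′, obtaining E and E′. Suppose there are N₁ distinct slopes s_i on T, N₁ distinct slopes s′_i on T′, and homeomorphisms E(s_i) → E′(s′_i) taking P(s_i) to P′(s′_i). Then some homeomorphism E → E′ takes s_i to s′_i for some i.*

*Proof.* Choose L₁ ≥ L₀ with 224C/L₁² < ε. By Proposition 4.1, any 224 fillings along slopes of normalised length at least L₁ have a common good τ.

Given such a τ, let X be the exterior of Σ_τ(P) in P, and define X′ similarly. Exteriors of geodesic links are hyperbolic [Ko]. Each filling P(s) under consideration is X with solid torus caps attached. Since τ is good, we may identify the cores of these caps with Σ_τ(P(s)), without changing the boundary. An isometry between two such fillings preserves Σ_τ. It therefore induces a homeomorphism of the drilled manifolds that carries caps to caps, and by (F4) we may take this to be an isometry.

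Tag each solid torus cap by the homeomorphism type of the triple (drilled manifold, boundary torus, filling slope). By (F4), at most three slopes on T have the same tag.

(1) Suppose four slopes give the same manifold. Comparing multisets of tags shows that all four have the same tag, which is impossible.

(2) If N₁ is large, there are 112 indices for which both slopes have normalised length at least L₁. Choose τ good for all of these fillings. Among the 112 slopes s_i there are 38 with distinct tags. Give the original caps of E and E′ one common new tag.

Lemma 3.1 now applies. Split the 38 indices into 19 disjoint pairs. Four of these pairs induce the same map β, and Lemma 3.1(3) gives the required homeomorphism. ∎

**Proof of Theorem C.** Take 2N₁ pairwise non-homeomorphic common fillings. Their slopes are distinct on each manifold. After possibly reversing the orientation of one manifold, N₁ of the homeomorphisms preserve orientation. Apply Proposition 5.1(2). ∎

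## 6. Proof of Theorem A

Let Ω ⊂ Sh(K,K′) be a finite set of nonzero slopes r = p/q, with q ≥ 1. Assume:

**(∗)** Either |p| ≥ 2 for all r ∈ Ω, or no JSJ torus of E(K) has winding number zero.

We show that K = K′ if |Ω| exceeds a universal constant. To *thin* Ω means to discard a universally bounded number of slopes, or to keep a universal positive proportion of them. We do this a bounded number of times.

Every slope characterises the unknot [KMOS], so assume both knots are nontrivial. Primes denote the objects associated with K′.

We use the following results of Moser [Mo] and Gordon [Go]. A torus knot T_{a,c}, or an (a,c)-cable with winding number c ≥ 2, has *fibre slope* ac. Put Δ = |p − qac|.

* The p/q-surgery on T_{a,c} is a lens space if Δ = 1. If Δ ≥ 2, it is Seifert fibred over S² with exceptional fibres of orders |a|, |c|, Δ.
* If Δ = 1, the p/q-surgery on the (a,c)-cable of J is J(p/(qc²)). If Δ ≥ 2, the filled cable space is Seifert fibred over the disc with exceptional fibres of orders c and Δ.
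* The p/q-surgery on a knot of winding number w in a solid torus has first homology ℤ ⊕ ℤ/gcd(p,w). If w ≠ 0, its rational longitude has slope p/(qw²).

### Step 1. Cables and torus knots

Discard the fibre slope of K, if there is one. If K is the (a,c)-cable of a nontrivial knot, discard the two integer slopes with Δ = 1. Then thin so that Δ = 1 holds for all r ∈ Ω or for none.

If it holds for all, let J be the companion of the cable. In every other case put J = K and c = 1. Then
$$Y_r:=K(r)=J(s),\qquad s=r/c^2 .$$
If c ≥ 2 and J has a fibre slope e, then |p − qc²e| = |qc(a − ce) ± 1| ≥ 3. So this reduction cannot occur a second time. Treat K′ in the same way.

**It suffices to prove that J = J′ and that s = s′ for one r ∈ Ω.** Indeed, then c = c′. If c ≥ 2, then qc|a − a′| ≤ 2 with q ≥ 2, so a = a′.

Suppose J = T_{a,b}, and put e = ab. Then Y_r is an atoroidal Seifert manifold. When J′ is not a torus knot, Step 2 shows that J′(s′) is hyperbolic or toroidal after thinning. So J′ = T_{a′,b′}.

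If three of the Y_r are not lens spaces, compare the products of the orders of their exceptional fibres. This gives
$$|e|\,|r-c^2e|=|e'|\,|r-c'^2e'|$$
for three values of r. The squares of the two sides then agree as polynomials, so e = e′ and c = c′. Comparing the orders themselves now gives J = J′.

Otherwise some Y_r with q ≥ 3 is a lens space. Then c = c′ = 1 and |p − qe| = |p − qe′| = 1, so e = e′. By the surgery formula of [BL], the symmetrised Alexander polynomials of J and J′ have equal second derivatives at 1. That is, (a²−1)(b²−1) = (a′²−1)(b′²−1). Again J = J′.

From now on neither J nor J′ is a torus knot.

### Step 2. A labelled tree

Let P be the outermost JSJ piece of E(J). After thinning, one of the following holds for all r ∈ Ω.

* **Type I.** P is hyperbolic, and s has normalised length at least L₁.
* **Type II.** P is a composing space with two summands, and s is an integer. Then P(s) = T² × I.
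* **Type III.** P is a cable or composing space, and P(s) is a Seifert manifold with incompressible boundary other than T² × I.

In type II the two pieces adjacent to P become adjacent to each other. If both are Seifert fibred, their fibres are not meridians, so they match for at most one s. In type III, P(s) may be the twisted I-bundle over the Klein bottle. Its second fibre slope is then its rational longitude, which matches the neighbouring fibre for at most one s. Discard these slopes.

By (F3), the JSJ tori of Y_r are now those of E(J), except that two of them become parallel in type II. On each Seifert piece we use its unique fibration over an orientable base.

Thicken each JSJ torus of Y_r to a *collar* T² × I. In type II take P(s) as one of the collars. The pieces and collars are the vertices of a tree that does not depend on r. Call P(s) its *root*. All leaves are pieces, so the tree has even diameter and its centre is a vertex.

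Choose homeomorphisms φ_r : Y_r → Y′_r respecting these decompositions. They preserve centres, but need not preserve roots.

For a piece Q with boundary torus T, define a finite set m(Q,T) of slopes. If Q is Seifert fibred, it consists of the fibre slope. If Q is hyperbolic, it consists of the two shortest slopes on the cusp, together with any ties. Define three labellings of the vertices, each invariant under homeomorphisms. Vertices not mentioned get a blank label.

* **I.** Label each hyperbolic piece by its homeomorphism type.
* **II.** Label the collar between pieces Q₁ and Q₂ by ΣΔ(u,v)², summed over u ∈ m(Q₁,T) and v ∈ m(Q₂,T). Here Δ is the intersection number.
* **III.** For a Seifert piece Q, fill each boundary torus T along a slope in m(Q̂,T) other than the fibre of Q, where Q̂ is the piece across T. Label Q by the Euler number of the resulting closed Seifert fibration, averaged over all choices.

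In each type, the labelling with the same number is independent of r away from the root. The label of the root is an at most three-to-one function of r, for the following reasons.

In type I this is Proposition 5.1(1). In type II the gluing is μ₁ = μ₂ and λ₁ + λ₂ = −sμ₁. Both sets m contain a non-meridional slope, so the label is a nonconstant quadratic polynomial in s. In type III the label is a nonconstant Möbius function of s.

Thin Ω so that the root label is injective in r, for both knots. Labelling I is independent of r in types II and III, and labelling II is independent of r in type III. Comparing multisets of labels therefore shows that K and K′ have the same type. Use the labelling of that type from now on.

Apply cancellation to the multisets of pairs (label, distance from the centre). It shows that the two roots have the same distance n from their centres. Let
$$P(s)=Q_0,\ Q_1,\ \dots,\ Q_n$$
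be the path from the root to the centre.

For k < n, the torus T_k = Q_k ∩ Q_{k+1} splits Y_r into a part W_k(r) containing the root and a knot exterior Z_k independent of r. The manifold W_k(r) is the s-surgery on J inside a solid torus. Let w_k ≥ 0 be the winding number of J in that solid torus. Then w_k divides w_{k+1}.

Let m be least such that φ_r(Q_m) = Q′_m for all r ∈ Ω. We claim that

$$w_k\neq0\quad\text{for all }k<m.\tag{5}$$

Under the second alternative of (∗) this is immediate. Under the first, suppose m ≥ 1 and choose r with φ_r(Q_{m−1}) ≠ Q′_{m−1}. Then φ_r takes W_{m−1}(r) to a complementary component of Q′_m that does not contain the root. That component is a knot exterior, so its first homology is ℤ. Thus gcd(p,w_{m−1}) = 1. Since |p| ≥ 2, we get w_{m−1} ≠ 0, and (5) follows.

### Step 3. Descent to the root

Put N₂ = max(N₁,8). Say that Ω′ ⊂ Ω is *matched at level k* if a single homeomorphism Z_k → Z′_k extends to a homeomorphism Y_r → Y′_r for every r ∈ Ω′. These extensions can be chosen to respect the decompositions, so they take Q_k to Q′_k.

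**Lemma 6.1.**

(a) *If m ≥ 1 and |Ω| ≥ 12N₂, then some Ω′ ⊂ Ω of size N₂ is matched at level m − 1.*

(b) *If 1 ≤ k < m and a set Ω′ of size N₂ is matched at level k, then it is matched at level k − 1.*

No slopes are lost in (b). This matters because m is unbounded.

*Proof.* In (a) put k = m. In (b) replace the φ_r by the given extensions, which all induce the same map on H₁(T_k). In both parts write Q = Q_k and T = T_{k−1}, so that φ_r(Q) = Q′.

Regard the complementary components of Q as caps, each tagged by the multiset of labels of its vertices. The caps W_{k−1}(r) on T have pairwise distinct tags. The other caps and their tags do not depend on r.

*Case 1: Q is hyperbolic.* Apply Lemma 3.1 with X = Q. For (a), form 6N₂ disjoint pairs of slopes. At least N₂ of them give the same β. By Lemma 3.1(3), the first members of these pairs are matched at level k − 1.

For (b), it suffices to show that all h_{ij} induce the same map on H₁(T). By their formula, they all take T_k to T′_k and induce the same map on H₁(T_k). So any two differ by an isometry u of Q that preserves T and acts trivially on H₁(T_k).

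View Q as a link exterior as in (F2). The components corresponding to T and T_k have linking number ±w_k/w_{k−1}, which is nonzero by (5). So H₁(T) injects into H₁(Q). Moreover the meridians of Z_k and Z_{k−1} satisfy μ_k = ±(w_k/w_{k−1})μ_{k−1} in the torsion-free group H₁(Q). Hence u fixes μ_{k−1} ∈ H₁(T). By (F4), u acts trivially on H₁(T).

*Case 2: Q is a collar, a cable space or a torus knot exterior.* There is at most one cap besides the one on T. In (a), the tags show that φ_r(T) = T′ for all but at most one r. These maps restrict to homeomorphisms Z_{k−1} → Z′_{k−1}. By (F1), at least half of them induce the same map on H₁(T).

In (b), all φ_r take T to T′. They induce the same map on H₁(T), because H₁(T;ℚ) ≅ H₁(Q;ℚ) ≅ H₁(T_k;ℚ).

Torus homeomorphisms with the same action on homology are isotopic. So in either part one of the restrictions serves for all the slopes.

*Case 3: Q is a composing space.* Orient the fibres of Q and Q′ so that the φ_r preserve their orientations. In (a) this is possible for at least half of the slopes. In (b) it is possible for all of them, because T_k contains a fibre.

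Apply cancellation to the homeomorphism types of triples (complementary component, oriented fibre on its boundary, tag). It gives two conclusions.

First, the knots with exteriors Z_{k−1} and Z′_{k−1} have the same oriented summands. So there is a homeomorphism ψ : Z_{k−1} → Z′_{k−1} taking (μ,λ) to (μ′,λ′), where μ and μ′ are the oriented fibres.

Second, for each r there is a homeomorphism χ_r : W_{k−1}(r) → W′_{k−1}(r) taking μ to μ′. It takes λ to λ′ + jμ′ for some integer j.

Let σ and σ′ be the slopes of the rational longitudes of W_{k−1}(r) and W′_{k−1}(r). By (5), σ is finite, and χ_r gives σ′ = σ + j. Now fill every boundary torus of Q along the rational longitude of its cap. The resulting Seifert fibration has Euler number σ, up to a universal sign convention. The same construction for Q′ gives σ′, and φ_r identifies the two fibrations. So σ = σ′ and j = 0. Therefore ψ and χ_r glue together. ∎

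### Step 4. The root

By Lemma 6.1, or directly if m = 0, there are N₂ slopes r with homeomorphisms J(s) → J′(s′) taking P(s) to P′(s′).

If P is hyperbolic, Proposition 5.1(2) and (F1) give J = J′, and s = s′ for some r.

If P is a cable space, so is P′, by counting boundary tori. Take one of the homeomorphisms. It identifies the companion exteriors, and by (F1) it preserves numerical slopes on their boundaries. For an (a,b)-cable, the fibre of P(s) has slope a/b on this torus and the rational longitude of P(s) has slope s/b². Both are preserved, so J = J′ and s = s′.

If P is a composing space, so is P′. One of the homeomorphisms matches the exteriors of the summands, sending (μ_i,λ_i) to ±(μ′_i,λ′_i) after reindexing. In H₁(P(s);ℚ), all the μ_i equal one nonzero class μ, and Σλ_i = −sμ. So the signs all agree, which gives J = J′, and then s = s′.

By Step 1, K = K′. Allowing for the discarded slope 0, this proves Theorem A. ∎
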